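\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{lmodern}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\tor}{\textup{tor}}
\newcommand{\loc}{\textup{loc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\d}{\,\mathrm{d}}

\title[Quotients of solutions in arbitrary open sets]{Continuity of quotients of solutions to fractional $p$-Laplacian equations in arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

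\begin{abstract}
The quotient of two non-negative fractional $p$-harmonic functions which vanish on a common part of the complement of an arbitrary open set is shown to be continuous up to the boundary, with a modulus that does not depend on the set. The modulus is of H\"older type for $p\ge2$ and logarithmic for $1<p<2$. Right-hand sides are allowed. Then, an example shows that H\"older continuity fails for every $1<p<2$ and $0<s<1$ in every dimension $n\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

Ataei \cite[Thm.~1.3]{A} proved a global boundary Harnack inequality for the fractional $p$-Laplacian in bounded Wiener regular sets. It bounds the quotient of two positive solutions from above and below by constants which depend on the set. We prove a local estimate for the modulus of continuity of such a quotient, uniform over all open sets, and we find the values of $p$ for which it is a H\"older estimate.

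Let $p>1$, $0<s<1$, $B_r=B(0,r)$, and
\[
(-\Delta_p)^su(x)=2\,\mathrm{P.V.}\int_{\R^n}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+ps}}\d y .
\]
Equations and zero exterior values are understood in the weak sense of Section \ref{sec:prelim}. The size of a function is measured by
\[
\|u\|_*:=\Big(\int_{\R^n}|u|^{p-1}\d m\Big)^{\frac1{p-1}},\qquad \d m:=\max\{1,|y|\}^{-n-ps}\d y .
\]
Let $\Omega\subset\R^n$ be open, $H\ge1$ and $\delta,\kappa\in(0,1]$. We consider functions $u\ge0$ on $\R^n$ which vanish on $B_1\setminus\Omega$ and solve $(-\Delta_p)^su=f$ in $\Omega\cap B_1$, under the conditions
\begin{gather}
\|u\|_*\le H,\qquad \delta-2\int_{\R^n}\frac{u^{p-1}(y)}{(\delta+|x-y|)^{n+ps}}\d y\le f(x)\le H,\label{eq:H1}\\
|f(x)-f(x')|\le H\big(|x-x'|+u(x)+u(x')\big)^\kappa,\label{eq:H2}
\end{gather}
for $x,x'\in\Omega\cap B_1$. The lower bound in \eqref{eq:H1} is modelled on the one in \cite{A}. Condition \eqref{eq:H2} admits H\"older continuous functions as well as terms bounded by a positive power of $u$.

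Our main result is the following.

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^n$ be any open set. Let $u$ and $v$ be two functions as above, each satisfying \eqref{eq:H1} and \eqref{eq:H2} with its own right-hand side. Then $u,v>0$ in $\Omega\cap B_{1/2}$, and for all $x,y\in\Omega\cap B_{1/2}$,
\begin{equation}\label{eq:main}
\frac1C\le\frac{u(x)}{v(x)}\le C,\qquad\Big|\frac{u(x)}{v(x)}-\frac{u(y)}{v(y)}\Big|\le C\,\omega_p(|x-y|),
\end{equation}
where
\[
\omega_p(r):=\begin{cases}r^\alpha,&\text{if }p\ge2,\\[2pt] \big(\log\frac2r\big)^{-\frac{p-1}{2-p}},&\text{if }1<p<2.\end{cases}
\]
The positive constants $C,\alpha$ depend only on $n,s,p,H,\delta,\kappa$. The first estimate in \eqref{eq:main} does not require \eqref{eq:H2}.
\end{thm}

The second estimate is false without \eqref{eq:H2}, see Remark \ref{rem:rhs}. If $f=0$ and $\|u\|_*=1$, both conditions hold with $H=\kappa=1$ and $\delta=3^{-n-ps}$. Hence, scaling gives the next statement.

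\begin{cor}\label{cor:harm}
Let $\Omega\subset\R^n$ be open. Let $u,v\ge0$ be nontrivial functions which vanish on $B(x_0,R)\setminus\Omega$ and satisfy $(-\Delta_p)^su=(-\Delta_p)^sv=0$ in $\Omega\cap B(x_0,R)$. Then
\[
\Big|\log\frac{u(x)}{v(x)}-\log\frac{u(y)}{v(y)}\Big|\le C\,\omega_p\Big(\frac{|x-y|}R\Big),\quad\text{for }x,y\in\Omega\cap B(x_0,R/2),
\]
where $C$ and $\alpha$ depend only on $n,s,p$.
\end{cor}

For a bounded open set $\Omega$, let $V_0(\Omega)$ be the closure of $C_0^\infty(\Omega)$ in $W^{s,p}(\R^n)$, and let the torsion function $u_\tor\in V_0(\Omega)$ solve $(-\Delta_p)^su_\tor=1$ in $\Omega$. In the global setting of \cite[Thm.~1.3]{A}, with zero exterior data, we obtain the following.

\begin{cor}\label{cor:global}
Let $\Omega$ be a bounded open set, $K\subset\Omega$ measurable, $D>0$ and $1\le q<\infty$. Let $0\le u\in V_0(\Omega)$ satisfy $\|u\|_{L^q(\Omega\setminus K)}\ge D$ and $(-\Delta_p)^su=f$ in $\Omega$, where
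\[
-2(\diam\Omega)^{-n-ps}\int_Ku^{p-1}\d y\le f\le1 .
\]
Then $C^{-1}\le u/u_\tor\le C$ in $\Omega$. If \eqref{eq:H2} holds in $\Omega$, then $u/u_\tor$ extends to $\overline\Omega$ with modulus of continuity $C\omega_p(r/\diam\Omega)$. The constants depend only on $n,s,p,q,D,\diam\Omega$ and, in the second assertion, on $H,\kappa$.
\end{cor}

The second theorem shows that the change of behavior at $p=2$ is real.

\begin{thm}\label{thm:counter}
Let $1<p<2$ and $ps<n$. There are a number $A>0$, an open set $\Omega\subset B_1$, and functions $u,v:\R^n\to[0,1]$ with the following properties. They vanish on $B_2\setminus\Omega$, they are positive in $\Omega$ and satisfy $(-\Delta_p)^su=(-\Delta_p)^sv=0$ there, and
\[
\Big|\frac{u(x_j)}{v(x_j)}-\frac{u(y_j)}{v(y_j)}\Big|\ge\big|\log|x_j-y_j|\big|^{-A}
\]
for some points $x_j\ne y_j$ of $\Omega$ tending to $0$. In particular, $u/v$ is not H\"older continuous with any exponent.
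\end{thm}

If $n\ge2$, the condition $ps<n$ follows from $p<2$. So in these dimensions \emph{the H\"older form of the boundary Harnack inequality holds in all open sets if and only if $p\ge2$}, and for $p<2$ the best modulus lies between two powers of the logarithm. We do not determine the best power. We also do not decide whether H\"older continuity fails when $n=1$, $p<2$ and $ps\ge1$.

Let us compare with earlier work. For $p=2$, H\"older continuity of quotients in Lipschitz domains is due to Bogdan \cite{B}. Bogdan, Kulczycki and Kwa\'snicki \cite{BKK} proved boundedness and uniform decay of the relative oscillation in arbitrary open sets. See \cite{JK,RS} for other linear operators, and \cite{AT} for the linear predecessor of \cite{A}. For $p\neq2$ and $C^{1,1}$ domains, H\"older continuity of $u/\operatorname{dist}(\cdot,\partial\Omega)^s$ was proved in \cite{IMS1,IM}, see also \cite{IM2}. The closest result known to us is that of Nystr\"om \cite{N}. He proves Corollary \ref{cor:harm} in sufficiently flat Reifenberg domains for $2\le p<2/(1-s)$, using interior $C^{1,\alpha}$ regularity and non-degeneracy of the gradient.

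In a general open set nothing prevents the kernel $|v(x)-v(y)|^{p-2}|x-y|^{-n-ps}$ of the linearized equation from degenerating, and this is the main obstacle. We use instead a local comparison principle, Lemma \ref{lem:key}, which requires no non-degeneracy. For $p>2$ it reduces the oscillation of the quotient only at certain scales, and we show that $v$ itself becomes flatter at all the others. For $p<2$, a set on which $v$ is constant is a perfect conductor for the linearized equation. The example consists of two such sets, which carry different values of $u/v$ through many scales. We realize them by perforation, in the spirit of \cite{CM,DM,F}. The idea of trading far values of a solution for a right-hand side comes from \cite[Lem.~2.8]{IMS} and \cite{IMS1}, and it is also central in \cite{A}.

The paper is arranged as follows. Section \ref{sec:prelim} fixes the notation and recalls basic estimates. The local comparison principle is proved in Section \ref{sec:comp}, and Theorem \ref{thm:main} and Corollary \ref{cor:global} in Section \ref{sec:BH}. Section \ref{sec:example} contains the example.

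\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and spaces}
We write $L=(-\Delta_p)^s$, $J(t)=|t|^{p-2}t$, $\beta=\min\{1,p-1\}$, and
\[
Da=a(x)-a(y),\qquad k=k(x,y)=|x-y|^{-n-ps},\qquad \d\mu=k\d x\d y .
\]
Suprema and oscillations are essential ones, and $c,C$ are positive constants which may change from line to line. We often use the elementary equivalence
\begin{equation}\label{eq:J}
|J(A)-J(B)|\asymp|A-B|\,(|B|+|A-B|)^{p-2},\qquad A,B\in\R .
\end{equation}

Let $L^{p-1}_{ps}$ be the space of functions with $\|a\|_*<\infty$. For a bounded open set $O$, the space $V_0(O)$ embeds compactly into $L^p$. If $\psi\in W^{s,p}(\R^n)$ and $|\psi|\le\phi\in V_0(O)$, then $\psi\in V_0(O)$.

\subsection{Weak solutions}
\begin{defn}
Let $a\in W^{s,p}_\loc(O)\cap L^{p-1}_{ps}$. We write $La\le f$ in $O$ if
\[
\langle La,\psi\rangle:=\iint_{\R^n\times\R^n}J(Da)\,D\psi\d\mu\le\int f\psi\d x\quad\text{for all }0\le\psi\in C_0^\infty(O),
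\]
and similarly for $\ge$ and $=$. Given a ball $B$, we say that $a$ \emph{vanishes on} $B\setminus\Omega$ if $\eta a\in V_0(\Omega\cap B)$ for every Lipschitz function $\eta$ with compact support in $B$.
\end{defn}

Solutions with bounded right-hand side are continuous in $O$, see \cite{DKP,Co}. We use freely the solvability of the Dirichlet problem and the comparison principle, see \cite[Sec.~2]{KLL}. In an open set $U$ we split $L=L_U+T_U$, where $L_U$ is defined by integrating over $U\times U$ only and
\[
T_Ua(x):=2\int_{U^c}J(a(x)-a(y))\,k\d y .
\]
In particular, for $u\ge0$,
\begin{equation}\label{eq:cut}
L(u1_U)(x)=Lu(x)+2\int_{U^c}\big[J(u(y)-u(x))+u^{p-1}(x)\big]k\d y,\quad\text{in }U .
\end{equation}

\begin{lem}\label{lem:kato}
\textup{(i)} If $La\le f\in L^\infty_\loc(O)$ in $O$ and $t\in\R$, then $L\max\{a,t\}\le f1_{\{a>t\}}$ in $O$. The same holds for $L_O$.

\textup{(ii)} If $a\ge0$ vanishes on $B\setminus\Omega$ and $La\le f\in L^\infty$ in $\Omega\cap B$, then $La\le f1_{\{a>0\}}$ in $B$.
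\end{lem}

\begin{proof}
Take $t=0$ in (ii). Put $\hat a=\max\{a,t\}$ and $\theta=\min\{1,(a-t)_+/\varepsilon\}$, and let $\psi\ge0$ be a test function in $O$, respectively in $B$. In both cases $\theta\psi$ is admissible. If $a(x)\ge a(y)$, then
$J(Da)D(\theta\psi)\ge\theta(x)J(D\hat a)D\psi$,
as one sees by treating $a(y)>t$ and $a(y)\le t$ separately. Integrate and let $\varepsilon\to0$.
\end{proof}

\begin{prop}\label{prop:bound}
Let $La\le A^{p-1}$ in $B_2$, where $A\ge0$. Then, for every $\theta\in(0,1]$,
\begin{align}
\sup_{B_1}a&\le\theta\big(\|a_+\|_*+A\big)+C_\theta\|a_+\|_{L^p(B_2)},\label{eq:LB1}\\
\sup_{B_1}a&\le C\big(\|a_+\|_*+A\big),\label{eq:LB2}
\end{align}
where $C=C(n,s,p)$ and $C_\theta=C(n,s,p,\theta)$.
\end{prop}

\begin{proof}
Estimate \eqref{eq:LB1} is the local boundedness theorem, see \cite[Thm.~1.1]{DKP} for $A=0$ and \cite{Co} for right-hand sides. (The constant $A$ enters the Caccioppoli inequality in the same way as the tail.) Let $1\le r<r'\le3/2$ and apply \eqref{eq:LB1} in balls of radius $(r'-r)/2$ centered in $B_r$. Since $\|a_+\|_{L^p(B_{r'})}^p\le C\|a_+\|_*^{p-1}\sup_{B_{r'}}a_+$, Young's inequality gives
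\[
\sup_{B_r}a_+\le\tfrac12\sup_{B_{r'}}a_++C(r'-r)^{-C}\big(\|a_+\|_*+A\big).
\]
The usual iteration yields \eqref{eq:LB2}.
\end{proof}

\section{A local comparison principle}\label{sec:comp}

In this section constants depend only on $n,s,p$, and $\gamma:=(1+s)/2$. Double integrals are taken over $B_2\times B_2$. For $p>2$ we consider $v\in W^{s,p}(B_2)\cap L^{p-1}_{ps}$ and numbers $M\in\R$, $\sigma>0$ with
\begin{equation}\label{eq:v}
v\le M\ \text{ in }B_2,\qquad\|v-M\|_*\le\sigma,\qquad Lv\le\sigma^{p-1}\ \text{ in }B_2,
\end{equation}
and we put $g:=M+\sigma-v$. Thus $g\ge\sigma$ in $B_2$.

We begin with a Hardy inequality for the linearized kernel. The test function is the familiar one from ground state representations and logarithmic lemmas, cf.\ \cite{FS,DKP}.

\begin{lem}\label{lem:hardy}
Let $p>2$ and assume \eqref{eq:v}. If $\phi\in W^{s,p}(\R^n)$ is bounded and vanishes outside $B_1$, then
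\[
\iint\phi^2(x)|Dv|^{p-2}|x-y|^{2\gamma}\d\mu\le C\iint|Dv|^{p-2}|D\phi|^2\d\mu+C\int\phi^2g^{p-2}\d x<\infty .
\]
\end{lem}

\begin{proof}
The right-hand side is finite by H\"older's inequality. Since $|T_{B_2}v|\le Cg^{p-1}$ in $B_1$, testing with $\phi^2/g$ gives
\[
-\iint|Dv|^{p-2}\,Dg\,D(\phi^2/g)\d\mu\le C\int\phi^2g^{p-2}\d x .
\]
Let $\tau=|Dg|/\max\{g(x),g(y)\}$. If $g(x)\ge g(y)$, then
\begin{align*}
Dg\,D(\phi^2/g)&=\tau\phi^2(x)-\frac{\tau}{1-\tau}\phi^2(y)\\
&\le\tau\big(2\phi(y)D\phi+|D\phi|^2\big)-\tau^2\phi^2(y)\le3|D\phi|^2-\tfrac12\tau^2\phi^2(y).
\end{align*}
As $\phi^2(x)\le2\phi^2(y)+2|D\phi|^2$, the asserted inequality follows with $\tau^2$ in place of $|x-y|^{2\gamma}$. This takes care of the pairs with $\tau\ge|x-y|^\gamma/8$. For the remaining pairs $\tau\le1/2$, and so $|Dv|\le g(x)|x-y|^\gamma$. They contribute at most $C\int\phi^2g^{p-2}\d x$, because $\int_{B_2}|x-y|^{p\gamma}k\d y\le C$.
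\end{proof}

The next lemma is our main tool. It says that if $a$ exceeds $b$ only slightly in $B_2$, then a push from the right-hand sides or from the far values restores the order in $B_{1/2}$.

\begin{lem}\label{lem:key}
There is $C_0=C_0(n,s,p)$ with the following property. Let $\Omega$ be open and let $a,b\in W^{s,p}(B_2)\cap L^{p-1}_{ps}$ satisfy $La\le f_a$ and $Lb\ge f_b$ in $\Omega\cap B_2$, with $f_a,f_b$ bounded. Assume that $z:=(a-b)_+$ vanishes on $B_2\setminus\Omega$ and that $z\le t$ in $B_2$, where $t>0$. Let $v$ be one of the functions $a,b$. If $p\le2$, put $W=t^{p-1}$. If $p>2$, assume \eqref{eq:v} with $\sigma\ge t$ and put $W=tg^{p-2}$. Suppose that
\begin{equation}\label{eq:gain}
\G(x):=f_b(x)-f_a(x)+2\int_{B_2^c}\big[J(b(y)-v(x))-J(a(y)-v(x))\big]k\d y\ge C_0W(x)
\end{equation}
for a.e.\ $x\in\Omega\cap B_1$ with $a(x)>b(x)$. Then $a\le b$ a.e.\ in $B_{1/2}$.
\end{lem}

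\begin{proof}
Fix $x_0\in B_{1/2}$ and $0<r\le1/2$. Set $N=(n+ps)/(1-\gamma)>2$ and
\[
\zeta(x)=\Big(1-\frac{|x-x_0|}r\Big)_+,\quad\psi=z\zeta^N,\quad\phi=z\zeta^{N/2},\quad I=\big(J(Da)-J(Db)\big)D\psi .
\]
Where $\psi(x)>0$, we have $b(x)\le v(x)\le a(x)$, and therefore
\[
J(Da)-J(Db)\ge J(b(y)-v(x))-J(a(y)-v(x)).
\]
We test both inequalities with $\psi$ and use this for $y\notin B_2$. With $\mathcal I_\pm=\iint I_\pm\d\mu$, the result is
\begin{equation}\label{eq:test}
C_0\int W\psi\d x\le\mathcal I_--\mathcal I_+ .
\end{equation}

\emph{Step 1: the negative part.} Let $Z=z/t$ if $p\le2$, and $Z=(z/t)(g/\sigma)^{p-2}$ if $p>2$. For a small $\theta\in(0,1/2)$, define $\ell(x)=(\theta r\zeta(x))^{1/(1-\gamma)}$ and
\[
\mathcal R=\int W\psi(x)\int_{B_2\setminus B(x,\ell(x))}Z^\beta(y)\,k\d y\d x,\qquad\mathcal H=\iint\phi^2(x)|Dv|^{p-2}|x-y|^{2\gamma}\d\mu .
\]
When $p\le2$, all terms containing $|Dv|^{p-2}$, including $\mathcal H$, are to be omitted. By symmetry we only consider pairs with $\zeta(x)\ge\zeta(y)$ and $\zeta(x)>0$. Such a pair is called short if $|x-y|<\ell(x)$, and long otherwise. For a short pair,
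\begin{equation}\label{eq:short}
0\le D\zeta\le|x-y|/r\le\theta|x-y|^\gamma\zeta(x)\le\zeta(x)/2 .
\end{equation}

If $I<0$, then $z(y)>z(x)>0$ and $\psi(x)>\psi(y)$. In this case $Da-Db=Dz$, and \eqref{eq:J} gives
\[
|I|\le C\big(|Dz|^{p-1}+|Dv|^{p-2}|Dz|\big)D\psi .
\]
If the pair is short, we use $z(y)<z(x)\zeta^N(x)/\zeta^N(y)$ and $D\psi\le z(x)D(\zeta^N)$. By \eqref{eq:short},
\[
|Dz|\le C\theta|x-y|^\gamma z(x),\qquad D\psi\le C\theta|x-y|^\gamma\psi(x),
\]
and hence
\[
|I|\le Ct^{p-1}\psi(x)|x-y|^{p\gamma}+C\theta^2\phi^2(x)|Dv|^{p-2}|x-y|^{2\gamma}.
\]
If the pair is long, we use $|Dz|\le z(y)$, $D\psi\le\psi(x)$, and
\begin{equation}\label{eq:long}
z^{p-1}(y)+|Dv|^{p-2}z(y)\le2W(x)Z^\beta(y).
\end{equation}
For $p>2$, this follows from $t\le\sigma\le g$ and $|Dv|\le g(x)g(y)/\sigma$. Since $t^{p-1}\le W$ and $\gamma>s$, we arrive at
\begin{equation}\label{eq:neg}
\mathcal I_-\le C\Big(\int W\psi\d x+\theta^2\mathcal H+\mathcal R\Big),
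\end{equation}
with $C$ independent of $\theta$.

\emph{Step 2: absorbing $\mathcal H$.} Let $p>2$. We have
\[
|D\phi|^2=Dz\,D\psi+z(x)z(y)|D(\zeta^{N/2})|^2,
\]
and $|Dv|^{p-2}Dz\,D\psi\le CI_+$ by \eqref{eq:J}. The last term in the identity is at most $C\theta^2|x-y|^{2\gamma}\phi(x)\phi(y)$ for short pairs, and at most $\psi(x)z(y)$ for long pairs. Moreover, $\phi^2g^{p-2}\le W\psi$. So Lemma \ref{lem:hardy} and \eqref{eq:long} give
\[
\mathcal H\le C\Big(\mathcal I_++\theta^2\mathcal H+\mathcal R+\int W\psi\d x\Big).
\]
As $\mathcal H<\infty$, we can fix $\theta=\theta(n,s,p)$ so small that \eqref{eq:neg} implies $\mathcal I_-\le\mathcal I_++C(\int W\psi\d x+\mathcal R)$. In view of \eqref{eq:test}, we have for all $p>1$
\begin{equation}\label{eq:cacc}
C_0\int W\psi\d x\le C\int W\psi\d x+C\mathcal R .
\end{equation}

\emph{Step 3: iteration.} Put
\[
Y(r)=\int_{B(x_0,r)}Z\d y,\qquad S(r)=\int_{B_2\setminus B(x_0,r)}\frac{Z^\beta(y)}{|y-x_0|^{n+ps}}\d y .
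\]
Note that $W\psi$ is a constant multiple of $Z\zeta^N$, that $\zeta^N\ell^{-n-ps}=(\theta r)^{-N}$, and that $\int_{B(x_0,2r)}Z^\beta\d y\le CY(2r)^\beta$. Splitting the inner integral in $\mathcal R$ at $|y-x_0|=2r$, we get from \eqref{eq:cacc}
\begin{equation}\label{eq:rec}
\big(C_0-C-CS(2r)\big)\int Z\zeta^N\d x\le Cr^{-N}Y(2r)^{1+\beta}.
\end{equation}
Also $\int_{B_2}Z\d y\le A=A(n,s,p)$, where we use \eqref{eq:v} if $p>2$. We claim that $Y(4^{-i})\le A4^{-iN/\beta}$ for all $i\ge0$. If this is true for $i\le j$, then
\[
S(4^{-j})\le C+C\sum_{i<j}4^{i(n+ps)}4^{-iN}\le C .
\]
Hence, for $C_0$ large, \eqref{eq:rec} with $2r=4^{-j}$ yields
\[
Y(4^{-j-1})\le CC_0^{-1}A^{1+\beta}4^{-jN/\beta}\le A4^{-(j+1)N/\beta}.
\]
This proves the claim. Since $N>n$, it follows that $Z(x_0)=0$ whenever $x_0$ is a Lebesgue point of $Z$.
\end{proof}

Comparing with constants, we recover a form of the weak Harnack inequality of \cite{DKP1} which is convenient later.

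\begin{lem}\label{lem:wh}
Let $La\le A^{p-1}$ in $B_{32}$ with $A>0$. Put $M=\sup_{B_2}a$ and $e=\|(a-M)_+\|_*+A$. Then
\[
\sup_{B_{16}}a\le M+Ce,\qquad\|a-M\|_*\le Ce .
\]
\end{lem}

\begin{proof}
The first bound is \eqref{eq:LB2}. Let $b=M-e$, and choose $x_0\in\overline{B_2}$ such that $\sup_{B(x_0,r)}a\ge M$ for all $r>0$. For $0<r\le1$, the function $a_r=a(x_0+r\,\cdot)$ satisfies $(a_r-b)_+\le Ce$ in $B_2$ and $\|(a_r-b)_+\|_*\le Ce$. Consider Lemma \ref{lem:key} for the pair $a_r,b$, with $\Omega=\R^n$, $v=b$ and $g=\sigma=t=Ce$. Its conclusion is false, so \eqref{eq:gain} fails. Therefore
\[
\int_{|y|>2}(b-a_r)_+^{p-1}|y|^{-n-ps}\d y\le Ce^{p-1}.
\]
The case $r=1$ controls $(b-a)_+$ outside $B(x_0,2)$. In general, the integral of $(b-a)_+^{p-1}$ over $\{2r<|y-x_0|<4r\}$ is at most $Cr^ne^{p-1}$. Summing over dyadic $r$, we obtain $\|(b-a)_+\|_*\le Ce$.
\end{proof}

\section{Boundary Harnack inequality and continuity of the quotient}\label{sec:BH}

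In this section constants may also depend on $H,\delta,\kappa$. By Lemma \ref{lem:kato} and \eqref{eq:LB2}, a function satisfying \eqref{eq:H1} is bounded by $C$ in $B_{7/8}$. We work only in this ball, so we may assume $\kappa\le\beta$.

First, we move the far values into the right-hand side.

\begin{lem}\label{lem:trunc}
There is $\rho=\rho(n,s,p,H,\delta)\in(0,1/16]$ such that the following holds. If $u$ satisfies \eqref{eq:H1} and $x_0\in B_{3/4}$, then $\bar u=u1_{B(x_0,\rho)}$ solves $L\bar u=\bar f$ in $\Omega\cap B(x_0,\rho/2)$, where
\[
\delta/2-Cu^\beta\le\bar f\le C .
\]
If $f$ satisfies \eqref{eq:H2}, then so does $\bar f$, with $C$ in place of $H$.
\end{lem}

\begin{proof}
For $\xi\ge0$ and $0\le\tau\le C$ we have $|J(\xi-\tau)+\tau^{p-1}-\xi^{p-1}|\le C\tau^\beta(1+\xi)^{p-1}$. So \eqref{eq:cut} gives $|\bar f-f-\Phi|\le Cu^\beta$, where
\[
\Phi(x)=2\int_{B(x_0,\rho)^c}u^{p-1}(y)\,k\d y
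\]
is bounded and Lipschitz in $B(x_0,\rho/2)$. By \eqref{eq:H1}, $f+\Phi\ge\delta-2\delta^{-n-ps}\int_{B(x_0,\rho)}u^{p-1}\d y$, which is at least $\delta/2$ if $\rho$ is small.
\end{proof}

\begin{lem}\label{lem:compare}
Let $v$ satisfy \eqref{eq:H1}, $x_0\in B_{3/4}$ and $0<r\le\rho/8$. Let $a\ge0$ vanish on $B(x_0,4r)\setminus\Omega$, and assume $\|a\|_*\le1$ and $La\le1$ in $\Omega\cap B(x_0,4r)$. Then $a\le C_rv$ in $B(x_0,r/2)$, where $C_r$ depends also on $r$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:kato} and \eqref{eq:LB2}, $La\le1$ in $B(x_0,4r)$ and $a\le C_r$ in $B(x_0,2r)$. We apply Lemma \ref{lem:key} to $\varepsilon a(x_0+r\,\cdot)$ and $\bar v(x_0+r\,\cdot)$, with the first function as the distinguished one and $t=\sigma=C_r\varepsilon$. Then $W\le C_r\varepsilon^{p-1}$. Where $\varepsilon a>\bar v$, we have $v\le C_r\varepsilon$, and Lemma \ref{lem:trunc} together with $\bar v\ge0$ gives $\G\ge r^{ps}\delta/2-C_r\varepsilon^\beta$. Thus \eqref{eq:gain} holds for small $\varepsilon$.
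\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:compare}, used with constant $a$ in small balls inside $\Omega$, shows that $u,v>0$ in $\Omega\cap B_{3/4}$. Used with $r=\rho/8$ and multiples of $u$ and $v$, it gives $\Lambda^{-1}u\le v\le\Lambda u$ in $B_{3/4}$ for a constant $\Lambda\ge2$. This is the first estimate in \eqref{eq:main}.

Fix a point of $\Omega\cap B_{1/2}$, replace $u,v$ by their truncations around it from Lemma \ref{lem:trunc}, and move the point to the origin. Now $u,v\le C$ and $\Lambda^{-1}u\le v\le\Lambda u$ in all of $\R^n$. The new right-hand sides are denoted by $f_u,f_v$.

\emph{Step 1: the scheme.} Let $\eta=\frac\kappa2\min\{1,\frac{ps}{p-1}\}$. We will choose small constants $c_1,c_*,r_0$, in this order. Until the last step, $c$ and $C$ are independent of $c_*$ and $r_0$. Put $r_j=4^{-j}r_0$ and
\begin{gather*}
M_j=\sup_{B_{2r_j}}v,\qquad e_j=\big\|(v(r_j\,\cdot)-M_j)_+\big\|_*+r_j^{\frac{ps}{p-1}},\qquad N_j=M_j+e_j,\\
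\hat e_j=\big\||\cdot|^\eta\,(v(r_j\,\cdot)-M_j)_+\big\|_*+r_j^{\frac{ps}{p-1}-\eta}.
\end{gather*}
Note that $e_j\le\hat e_j$. If $p\le2$, every index $j\ge0$ is called \emph{good}. If $p>2$, an index is called good if $j\ge1$ and at least one of the following holds:
\[
\text{(a) }\ e_j\ge c_1N_j,\qquad\text{(b) }\ \hat e_j\le\epsilon_jN_j,\qquad\text{(c) }\ M_{j-1}-M_j\ge c_1\hat e_j .
\]
Here $\epsilon_j$ is defined recursively by $\epsilon_0=\Lambda-\Lambda^{-1}$ and
\[
t_j=c_*\epsilon_j^{1/\beta},\qquad\epsilon_{j+1}=\begin{cases}\epsilon_j-t_j,&\text{if $j$ is good},\\ \epsilon_j,&\text{otherwise}.\end{cases}
\]
For small $c_*$ we have $t_j\le\min\{1,\epsilon_j/4\}$ and $t_j\le4^\eta t_{j+1}$. We take $r_0\le\rho/64$ with $r_0^\eta\le t_0$, so that $r_j^\eta\le t_j$ for all $j$.

We claim that there are nested intervals $[\lambda_j^-,\lambda_j^+]$ of length $\epsilon_j$, beginning with $[\Lambda^{-1},\Lambda]$, such that
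\begin{equation}\label{eq:ind}
\lambda_j^-u\le v\le\lambda_j^+u,\quad\text{in }B_{2r_j}.
\end{equation}
Suppose that they are constructed up to the index $j$. If $j$ is not good, we keep the interval. So let $j$ be good.

\emph{Step 2: rescaling.} In Steps 2--4 we replace $u,v$ by $u(r_j\,\cdot)/N_j$ and $v(r_j\,\cdot)/N_j$, and rescale $f_u,f_v$ accordingly. We write $M,e,\hat e$ for $M_j,e_j,\hat e_j$ divided by $N_j$, and put $\epsilon=\epsilon_j$, $t=t_j$, $\varphi=r_j^{ps}/N_j^{p-1}$. Then $M+e=1$ and $\varphi\le e^{p-1}$. By Lemma \ref{lem:kato} and Lemma \ref{lem:wh},
\begin{equation}\label{eq:resc}
Lv\le C\varphi\ \text{ in }B_{32},\qquad\sup_{B_{16}}v\le M+Ce,\qquad\|v-M\|_*\le Ce .
\end{equation}
Since $\varphi\le1$ and $\kappa\le p-1$, we have $\varphi N_j^\kappa\le r_j^{ps\kappa/(p-1)}\le t$. Hence Lemma \ref{lem:trunc} gives, in $\Omega\cap B_1$,
\begin{equation}\label{eq:rhs}
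|f_u|+|f_v|\le C\varphi,\qquad\osc f_u+\osc f_v\le Ct,\qquad f_u\ge\delta\varphi/2-Ct .
\end{equation}

Put $\ell^\pm=\lambda_j^\pm\mp t$, so that $\ell^+-\ell^-\ge\epsilon/2$. We have to show that $v\le\ell^+u$ in $B_{1/2}$, or $v\ge\ell^-u$ in $B_{1/2}$. Define
\[
\tilde v=\min\{\max\{v,\ell^-u\},\ell^+u\}.
\]
By \eqref{eq:ind}, $|\tilde v-v|\le(t_j+\dots+t_{j-i})u$ in $B_{2\cdot4^i}$ for $i\le j$, and for $i=j$ this holds in $\R^n$. Therefore
\begin{equation}\label{eq:tilde}
u\asymp v\asymp\tilde v,\qquad|\tilde v-v|\le Ct|y|^\eta v,\quad\text{in }B_2^c .
\end{equation}
We will use Lemma \ref{lem:key} with $(a,b)=(v,\ell^+u)$ or $(a,b)=(\ell^-u,v)$, and with $v$ as the distinguished function. In both cases $(a-b)_+\le\Lambda t$ in $B_2$. The corresponding functions in \eqref{eq:gain} are
\[
\G^\pm=P^\pm\pm\big((\ell^\pm)^{p-1}f_u-f_v+E\big),
\]
where
\begin{align*}
P^\pm(x)&=2\int_{B_2^c}\big|J(\ell^\pm u(y)-v(x))-J(\tilde v(y)-v(x))\big|\,k\d y,\\
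E(x)&=2\int_{B_2^c}\big[J(\tilde v(y)-v(x))-J(v(y)-v(x))\big]k\d y .
\end{align*}

\emph{Step 3: the case that $p\le2$ or \textup{(a)} holds.} If $p>2$, we take $\sigma=C$ in \eqref{eq:v}. So $W\le Ct^\beta$ for all $p$.

We first show that $E$ is almost constant. For $0\le\tau\le1$ and $|y|\geq2$, let $\Delta(y,\tau)=J(\tilde v(y)-\tau)-J(v(y)-\tau)$. If $v(y),\tilde v(y)\ge2$, then $|\Delta(y,\tau)-\Delta(y,0)|\le C|\tilde v-v|v^{p-3}$. Otherwise both values are at most $C$, and $|\Delta(y,\tau)|\le C|\tilde v-v|^\beta$. In either case, by \eqref{eq:tilde},
\[
|\Delta(y,\tau)-\Delta(y,0)|\le C(t|y|^\eta)^\beta(1+v(y))^{(p-2)_+}.
\]
The integral of the right-hand side with respect to $m$ is at most $Ct^\beta$. Indeed, $\eta(p-1)<ps$ and $\|v\|_*\le C$, and we use H\"older's inequality if $p>2$. Moreover, $|\Delta(y,0)|\le Ct|y|^\eta v^{p-1}$ and $|k(x,y)-k(0,y)|\le C|y|^{-n-ps-1}$ for $x\in B_1$. It follows that
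\begin{equation}\label{eq:oscE}
\osc_{B_1}E\le Ct^\beta .
\end{equation}

Next, we claim that
\begin{equation}\label{eq:P}
P^+(x)+P^-(x')+\epsilon\varphi\ge c\epsilon,\quad\text{for }x,x'\in B_1 .
\end{equation}
Let $p\le2$. By \eqref{eq:J}, $P^+(x)+P^-(x')\ge c\epsilon\int_{B_2^c}v(1+v)^{p-2}\d m$. By \eqref{eq:resc} and the definition of $e$,
\[
1=M+e\le C\|v1_{B_2^c}\|_*+Ce\le C\|v1_{B_2^c}\|_*+C\varphi^{\frac1{p-1}} .
\]
Since $v^{p-1}\le\theta+C_\theta v(1+v)^{p-2}$ for every $\theta>0$, we get \eqref{eq:P}.

Let $p>2$. As $J'(\xi-\tau)\ge(p-1)(\xi-M)_+^{p-2}$ for $\tau\le M$, we have
\[
P^+(x)+P^-(x')\ge c\int_{B_2^c}\big[(\ell^+u-M)_+^{p-1}-(\ell^-u-M)_+^{p-1}\big]\d m\ge c\epsilon\int_{B_2^c}(\tilde v-M)_+^{p-1}\d m .
\]
The last inequality uses $(\ell^-u-M)_+\le(\ell^-/\ell^+)(\ell^+u-M)_+$. Treating $\tilde v\ge2$ and $\tilde v<2$ separately, we obtain from \eqref{eq:tilde} that $(v-M)_+\le C(\tilde v-M)_++Ct|y|^\eta$ in $B_2^c$. So (a) implies
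\[
c_1\le e\le C\|(\tilde v-M)_+1_{B_2^c}\|_*+Ct+\varphi^{\frac1{p-1}},
\]
and \eqref{eq:P} follows if $c_*$ is small.

By \eqref{eq:rhs}, \eqref{eq:oscE} and \eqref{eq:P},
\[
\inf_{\Omega\cap B_1}\G^++\inf_{\Omega\cap B_1}\G^-\ge c\epsilon-Ct^\beta .
\]
Since $t^\beta=c_*^\beta\epsilon$, one of the functions $\G^\pm$ satisfies \eqref{eq:gain} when $c_*$ is small.

\emph{Step 4: the case that $p>2$, \textup{(a)} fails, and \textup{(b)} or \textup{(c)} holds.} Now $M\ge1-c_1$. In case (c), \eqref{eq:resc} gives $\hat e\le Ce$. So in both cases $\hat e\le C(e+\epsilon)\le C$. By \eqref{eq:resc}, condition \eqref{eq:v} holds with $\sigma=C(e+\epsilon)\geq\Lambda t$, and $W=\Lambda tg^{p-2}$.

By the definition of $\hat e$,
\[
\varphi\le r_j^{\eta(p-1)}\hat e^{\,p-1}\le Ct\sigma^{p-2}.
\]
By \eqref{eq:tilde}, $\|(\tilde v-v)1_{B_2^c}\|_*\le Ct(1+\hat e)\le Ct$. Also $\|v-v(x)\|_*\le Cg(x)$ for $x\in B_1$. Hence \eqref{eq:J} and H\"older's inequality give $|E|\le Ctg^{p-2}$ in $B_1$, and so
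\begin{equation}\label{eq:Gflat}
\G^\pm\ge P^\pm-Ctg^{p-2},\quad\text{in }\Omega\cap B_1 .
\end{equation}

There is a set $S\subset B_{16}\setminus B_2$ with $|S|\ge c$ such that
\begin{equation}\label{eq:S}
v(y)\ge\tfrac12,\qquad|v(y)-v(x)|+\epsilon\ge cg(x),\quad\text{for }x\in B_1,\ y\in S .
\end{equation}
In case (b) we have $e\le\epsilon$, and we take $S=\{y\in B_4\setminus B_2:v(y)\ge M-C'e\}$. By \eqref{eq:resc} and Chebyshev's inequality, $|S|\ge c$ for a constant $C'$ independent of $c_1$. Then \eqref{eq:S} holds if $(1+C')c_1\le1/2$. In case (c) we have $\sup_{B_8}v\ge M+c_1e$. So \eqref{eq:LB1} with a small $\theta$ gives $\|(v-M)_+\|_{L^p(B_{16})}\ge ce$. As $v\le M+Ce$ in $B_{16}$, we can take $S=\{y\in B_{16}:v(y)\ge M+c'e\}$ with $c'$ small.

On $S$ we have $(\ell^+u-\tilde v)+(\tilde v-\ell^-u)\ge c\epsilon$. So, for one of the two signs, $|\ell^\pm u-\tilde v|\ge c\epsilon$ on a subset of $S$ of measure at least $|S|/2$. Furthermore, $|\tilde v-v|\le Ct=Cc_*\epsilon$ on $S$. For small $c_*$, \eqref{eq:J} and \eqref{eq:S} give $P^\pm\ge c\epsilon g^{p-2}$ in $B_1$ for this sign. By \eqref{eq:Gflat}, condition \eqref{eq:gain} holds if $c_*$ is small. This completes the proof of \eqref{eq:ind}.

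\emph{Step 5: decay of $\epsilon_j$.} If $p\le2$, then $\epsilon_{j+1}=\epsilon_j-c_*\epsilon_j^{1/(p-1)}$ for all $j$. So $\epsilon_j$ decays geometrically for $p=2$, and $\epsilon_j\le C(1+j)^{-(p-1)/(2-p)}$ for $p<2$.

Let $p>2$, and return to the unscaled functions. Put $X_j=\hat e_j/N_j$ and $q=4^{\eta-ps/(p-1)}<1$. For $j\ge1$, Minkowski's inequality and a change of variables give
\[
\hat e_j\le q\,\hat e_{j-1}+C(M_{j-1}-M_j),\qquad e_{j-1}\le Ce_j .
\]
Lemma \ref{lem:wh} at the scales $r_j$ and $r_{j-1}$ gives $M_{j-1}-M_j\le C\min\{e_j,e_{j-1}\}$. Hence $N_{j-1}\le N_j+Ce_j$. These constants do not depend on $c_1$. It follows that $X_j\le C_1X_{j-1}$ for all $j\ge1$. If $j$ is not good, then (a) and (c) fail, and for small $c_1$,
\[
X_j\le q\,\frac{1+Cc_1}{1-Cc_1}\,X_{j-1}\le\sqrt q\,X_{j-1}.
\]
Choose $A>0$ with $(1-c_*)^AC_1\le\sqrt q$. Then $\epsilon_{j+1}^AX_j\le\sqrt q\,\epsilon_j^AX_{j-1}$ for every $j\ge1$, good or not. Since $X_0\le Cr_0^{-ps/(p-1)}$, we get $\epsilon_{j+1}^AX_j\le Cq^{j/2}$. If $j\ge1$ is not good, then (b) fails, that is, $\epsilon_{j+1}=\epsilon_j<X_j$. Thus $\epsilon_j^{A+1}\le Cq^{j/2}$ for such $j$. At each good index, $\epsilon_j$ is multiplied by $1-c_*$. In conclusion, $\epsilon_j\le C4^{-\alpha j}$ for all $j$, with some $\alpha>0$.

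By \eqref{eq:ind}, the oscillation of $v/u$ in $\Omega\cap B_{2r_j}$ is at most $\epsilon_j$. As the center was an arbitrary point of $\Omega\cap B_{1/2}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Let $d=\diam\Omega$. Comparison with the torsion function of a ball shows that $u,u_\tor\le C$. Hence $\int_{\Omega\setminus K}u^{p-1}\d y\ge c$, and for $x\in\Omega$,
\[
f(x)+2\int_{\R^n}\frac{u^{p-1}(y)}{(\delta+|x-y|)^{n+ps}}\d y\ge\frac{2\int_\Omega u^{p-1}\d y}{(\delta+d)^{n+ps}}-\frac{2\int_Ku^{p-1}\d y}{d^{n+ps}}\ge c-C\delta\ge\delta
\]
if $\delta$ is small. After a translation and a dilation which place $\Omega$ inside $B_{1/2}$, Theorem \ref{thm:main} applies to $u$ and $u_\tor$.
\end{proof}

\begin{rem}\label{rem:rhs}
Some continuity of $f$ is necessary. Let $\Omega$ be a union of balls $U_j$, centered at points of norm $2^{-j}$ and with radii so small that $\int_\Omega|y|^{-n-ps}\d y<\infty$. Let $u\in V_0(\Omega)$ solve $Lu=f$, where $f$ equals $1$ and $2$ alternately on the balls. By \eqref{eq:cut}, $L(u1_{U_j})$ is bounded in $U_j$, uniformly in $j$, so $\sup_{U_j}u\to0$. By dominated convergence, $L(u1_{U_j})=f+\Phi+o(1)$ in $U_j$ for a constant $\Phi\ge0$, and similarly for $u_\tor$. The comparison principle then shows that $u/u_\tor$ has no limit at $0$.
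\end{rem}

\section{Failure of H\"older continuity for $p<2$}\label{sec:example}

In this section $1<p<2$, $ps<n$, and $r_j=8^{-j}$. A set is called symmetric if it is invariant under $x\mapsto-x$. The proof of Theorem \ref{thm:counter} is divided into several parts.

First, we construct a subsolution with two level sets that are visible at all small scales. Let $A_j=\{3r_j/8<|x|<r_j\}$.

\begin{lem}\label{lem:profile}
There are a symmetric open set $O$ with $0\in O\subset B_1$, an even function $w\in V_0(O)$, and constants $0<t_1<t_2<1$ and $j_0,d,c,C,C_*>0$ with the following properties. We have $0\le w\le1$ and $Lw\le C_*$ in $B_1$, and $w$ is locally bounded away from zero in $O$. For $t\in\{t_1,t_2\}$, the set $F=\{w=t\}$ lies in $\bigcup_{j\ge j_0}A_j$ up to a null set, and
\begin{align}
|F\cap A_j|&\ge cj^{-d}r_j^n,&&j\ge j_0,\label{eq:F}\\
\big|\{0<|w-t|<\theta\}\cap B_{r_j}\big|&\le C(j+1)^2\theta r_j^n,&&j\ge0,\ \theta>0.\label{eq:T}
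\end{align}
\end{lem}

\begin{proof}
Fix a unit vector $\mathbf e$ and put $b=2(p-1)/(n-ps)$. For $j\ge1$ and $i=1,2$, let $K_j^i$ be the union of the two closed balls with centers $\pm\frac{1+i}4r_j\mathbf e$ and radius $j^{-b}r_j/16$. Let $U_j^i$ be the union of the concentric open balls of radius $\varsigma r_j$, where $\varsigma\le1/16$ is chosen below, and let $\frac12U_j^i$ be the same with half the radius. Let $w_0$ be the torsion function of
\[
G=B_1\setminus\Big(\{0\}\cup\bigcup_{i,j}K_j^i\Big),
\]
multiplied by a positive constant so that $w_0\le1$. By Lemma \ref{lem:kato}, $Lw_0\le C_*$ in $B_1$.

For $r_{j+1}\le r\le r_j$, subadditivity and scaling of the capacity give
\[
\operatorname{cap}_{s,p}(\overline{B_r}\setminus G,B_{2r})\le C\sum_{l\ge j}(l^{-b}r_l)^{n-ps}\le Cj^{-2(p-1)}r^{n-ps}.
\]
So the Wiener integral $\int_0(r^{ps-n}\operatorname{cap}_{s,p}(\overline{B_r}\setminus G,B_{2r}))^{1/(p-1)}\frac{\mathrm dr}r$ converges. By \cite[Thm.~1.1]{KLL}, the origin is irregular. This means that there are a continuous datum $\phi$ of finite energy and a solution of $Lh=0$ in $G$, with $h-\phi\in V_0(G)$, which does not tend to $\phi(0)$ at $0$. After a change of sign, $a=(h-\phi(0)-\varepsilon)_+$ does not tend to zero at $0$, for some $\varepsilon>0$. It is a subsolution in $G$. It vanishes on $B_r\setminus G$ for small $r$, since $a\le|h-\phi|$ in $B_r$. Lemma \ref{lem:compare} gives $a\le Cw_0$ near $0$. Hence
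\[
M:=\lim_{r\to0}\sup_{B_r}w_0>0 .
\]
By dominated convergence and Lemma \ref{lem:wh}, $\|w_0(r\,\cdot)-M\|_*\to0$ as $r\to0$. Applying \eqref{eq:LB2} to $M-w_0$ in balls contained in $G$, we find $j_1=j_1(\varsigma)$ such that
\begin{equation}\label{eq:bulk}
w_0\ge3M/4,\quad\text{a.e.\ in }B_{r_{j_1}}\setminus\bigcup_{i,j}\tfrac12U_j^i .
\end{equation}

The formula $\pi(I)=\sum_{j\ge0}(j+1)^{-2}r_j^{-n}|\{w_0\in I\}\cap B_{r_j}|$ defines a finite measure on $\R$, whose maximal function is finite a.e. So we can choose $0<t_1<t_2<M/2$ with
\begin{equation}\label{eq:pi}
\pi\big((t_i-\theta,t_i+\theta)\big)\le C\theta,\quad\text{for all }\theta>0 .
\end{equation}
Let $j_0>j_1$ and $O=B_1\setminus\bigcup_{i,\,j<j_0}K_j^i$. For $l\ge j_0$, define $w_l\in V_0(O)$ by $w_l=\max\{w_0,t_i\}$ in $U_j^i$ for $j_0\le j\le l$, and $w_l=w_0$ elsewhere.

We claim that $Lw_l\le C_*$ in $B_1$, and it suffices to check this locally. Away from the closures of the modified sets $\frac12U_j^i$ it is clear, because $w_l=w_0$ there and $w_l\ge w_0$ everywhere. Let $U$ be one of the two balls in a modified set $U_j^i$. By Lemma \ref{lem:kato},
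\[
Lw_l\le(C_*-T_Uw_0)1_{\{w_0>t_i\}}+T_Uw_l,\quad\text{in }U .
\]
Where $w_0>t_i$, we have $T_Uw_l\le T_Uw_0$. The other points $x\in U$ lie in $\frac12U$, and there
\[
T_Uw_l(x)=2\int_{U^c}J(t_i-w_l(y))\,k\d y\le-cr_j^{-ps}+C\varsigma^nr_j^{-ps}+Cr_{j_1}^{-ps},
\]
with $c,C$ independent of $\varsigma$. The three terms come from $B_{2r_j}\setminus B_{r_j}$, from the other balls, and from $B_{r_{j_1}}^c$. The rest of the integral is non-positive by \eqref{eq:bulk}. We choose first $\varsigma$ small and then $j_0$ large, so that the sum is negative. This proves the claim.

Testing with $w_l$ shows that $w_l$ is bounded in $V_0(O)$. The increasing limit $w$ therefore lies in $V_0(O)$ and satisfies $Lw\le C_*$ in $B_1$. We have $w\ge t_1$ in $B_{r_{j_0}}$ and $w\ge w_0>0$ in $G$. Finally, $w=t_i$ on $K_j^i$ for $j\ge j_0$, which gives \eqref{eq:F} with $d=bn$. The remaining assertions follow from \eqref{eq:pi}.
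\end{proof}

From now on $w$ is fixed, and $\delta_0:=(t_2^{p-1}-t_1^{p-1})/20$. Testing $Lw\le C_*$ with $w\zeta^p$, where $\zeta$ is a cutoff function, gives the usual Caccioppoli estimate
\begin{equation}\label{eq:wen}
\iint_{B_{2r_j}\times\R^n}|Dw|^p\d\mu\le Cr_j^{n-ps},\qquad j\ge1 .
\end{equation}
We also need a pointwise inequality. Let $z$ be $(a-b)_+$ or $-(a-b)_-$, and assume $|z|\le\tau$ and $0\le\eta\le1$. Then
\begin{equation}\label{eq:pt}
\big(J(Da)-J(Db)\big)D(z\eta^2)\ge-C\min\big\{\tau^p|D\eta|^p,\ \tau^2|Db|^{p-2}|D\eta|^2\big\}.
\end{equation}
Indeed, let $z=(a-b)_+$; the other case follows by changing all signs. Up to exchanging $x$ and $y$, the left-hand side is negative only if $z(y)>z(x)>0$ and $D(z\eta^2)>0$. Then $D(z\eta^2)\le2\tau\eta(x)D\eta$ and $|Dz|\le2\tau D\eta/\eta(x)$, and the first bound follows from \eqref{eq:J}. The second follows from \eqref{eq:J} and $Dz\,D(z\eta^2)\ge-z(x)z(y)|D\eta|^2$.

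Second, we show that the two level sets transport a small oscillation through many scales.

\begin{lem}\label{lem:chain}
There are $\Theta_1,c,\gamma_0>0$ such that the following holds for every $\Theta_2\ge\Theta_1$ and all $\epsilon>0$ which are small in terms of $\Theta_2$. Let $\Theta\in[\Theta_1,\Theta_2]$ and $\lambda_\xi=(1+\xi\epsilon)^{1/(p-1)}$. Assume that a bounded function $U\in V_0(O)$ satisfies
\begin{equation}\label{eq:entropy}
\iint\big(J(DU)-J(\lambda_\xi Dw)\big)D(z\eta^2)\d\mu\le\Theta\epsilon\int\big((w^{p-1}-\xi)z+\delta_0|z|\big)\eta^2\d x
\end{equation}
for all $|\xi|\le2$, for both $z=(U-\lambda_\xi w)_+$ and $z=-(U-\lambda_\xi w)_-$, and for all $\eta\in V_0(B_2)$ with $0\le\eta\le1$. Then $\osc_{B_{r_N}}U/w\ge c\epsilon$ for some integer $N\ge\epsilon^{-\gamma_0}$.
\end{lem}

\begin{proof}
Let $I$ be the integrand on the left of \eqref{eq:entropy}. If $\eta=1$ on $B_1$, then $I\ge0$. The choices $\xi=2$ and $\xi=-1$ thus give $\lambda_{-1}w\le U\le\lambda_2w$. In particular, $|z|\le C\epsilon$ in all that follows. Put
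\[
\theta=\epsilon^{\frac{2-p}3},\qquad N=\big\lfloor\theta^{-\frac1{2d+7}}\big\rfloor .
\]
Let $t=t_1$ and $F=\{w=t\}$, and define
\[
\xi_j=t^{p-1}+5\delta_0+j\delta_0/N,\qquad E_j=\{x\in F\cap B_{r_j}:U(x)>\lambda_{\xi_j}t\}.
\]
We prove by induction that
\begin{equation}\label{eq:Ej}
|E_j|\le N^{-d-2}r_j^n,\quad\text{for }j_0\le j\le N .
\end{equation}

To start, take $\xi=t^{p-1}+3\delta_0$, $z=(U-\lambda_\xi w)_+$ and $\eta=\chi(w)$. Here $\chi$ is a fixed Lipschitz function with values in $[0,1]$ and $\chi(t)=1$, supported in $\{\tau>0:|\tau^{p-1}-t^{p-1}|<\delta_0\}$. By \eqref{eq:pt} and \eqref{eq:entropy}, $\Theta\epsilon\delta_0\int_Fz\d x\le C\epsilon^2$. If $\Theta_1$ is large, it follows that $U\le\lambda_{t^{p-1}+4\delta_0}t$ on at least half of $F$.

Now take $\xi=t^{p-1}+4\delta_0$ and $\eta=1$ on $B_1$. Then $I\ge|Dz|^p$ on $F\times F$, and $z=0$ on half of $F$. Hence $\int_Fz^p\d x\le C\Theta\epsilon^2$ and $|E_{j_0}|\le C\Theta\epsilon^{2-p}$. This gives \eqref{eq:Ej} for $j=j_0$ if $\epsilon$ is small.

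Let $j_0<j\le N$, and assume \eqref{eq:Ej} for the smaller indices. Take $\xi=\xi_j-\delta_0/(2N)$, $z=(U-\lambda_\xi w)_+$, and
\[
\eta=\big(1-|w-t|/\theta\big)_+\,\zeta,\qquad\zeta(x)=\min\{1,(2-|x|/r_j)_+\}.
\]
On $F$ we have $\eta=1_{B_{r_j}}$. So $I\ge0$ for pairs in $F\times F$, except possibly when exactly one point, say $x$, lies in $B_{r_j}$. Then $y\in A_l$ with $j_0\le l<j$, and $I=J(DU)z(x)$. Hence
\[
I\ge c(\epsilon/N)^{p-1}z(x)\quad\text{if }y\notin E_l,\qquad I\ge-C\epsilon^{p-1}z(x)\quad\text{if }y\in E_l .
\]
By \eqref{eq:F} for the index $j-1$ and the induction hypothesis,
\[
\iint_{F\times F}I\d\mu\ge\big(cN^{-d-1}-CN^{-d-2}\big)\epsilon^{p-1}r_j^{-ps}\int_{F\cap B_{r_j}}z\d x .
\]
For the other pairs, let $T=\{0<|w-t|<\theta\}$, which lies in $B_1$ for small $\epsilon$. Outside $F\times F$,
\[
|D\eta|\le\theta^{-1}|Dw|\max\{\zeta(x),\zeta(y)\}+|D\zeta|\max\{1_T(x),1_T(y)\}.
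\]
We use the second bound in \eqref{eq:pt} when the first of these two terms is the larger one, and the first bound otherwise. Note that $\int|D\zeta|^pk\d y\le Cr_j^n\max\{r_j,|x|\}^{-n-ps}$. By \eqref{eq:wen} and \eqref{eq:T},
\[
\iint_{(F\times F)^c}I\d\mu\ge-C\big(\epsilon^2\theta^{-2}+\epsilon^pN^2\theta\big)r_j^{n-ps}\ge-C\epsilon^pN^2\theta\,r_j^{n-ps}.
\]
The right-hand side of \eqref{eq:entropy} is non-positive for small $\epsilon$. Therefore $\int_{F\cap B_{r_j}}z\d x\le C\epsilon N^{d+3}\theta r_j^n$. Since $z\ge c\epsilon/N$ on $E_j$, we obtain
\[
|E_j|\le CN^{d+4}\theta r_j^n\le CN^{-d-3}r_j^n,
\]
and \eqref{eq:Ej} follows.

By \eqref{eq:F} and \eqref{eq:Ej}, $U/w\le\lambda_{t_1^{p-1}+6\delta_0}$ on a subset of $B_{r_N}$ of positive measure. The same argument applies with $t=t_2$, with $z=-(U-\lambda_\xi w)_-$, and with $-\delta_0$ in place of $\delta_0$ in the choices of $\xi$. It gives $U/w\ge\lambda_{t_2^{p-1}-6\delta_0}$ on another such subset. The two values differ by at least $c\epsilon$.
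\end{proof}

Third, we approximate subsolutions by solutions in perforated sets. Let $S_u=\{2<|x|<4\}$ and $S_v=\{2<|x|<3\}$. For an open set $\Omega\subset B_1$, let
\[
u_\Omega\in1_{S_u}+V_0(\Omega),\qquad v_\Omega\in1_{S_v}+V_0(\Omega)
\]
solve $Lu_\Omega=Lv_\Omega=0$ in $\Omega$. Then $0<v_\Omega\le u_\Omega\le1$ in $\Omega$. Both functions increase with $\Omega$, and they are even if $\Omega$ is symmetric. By minimality of the energy, their restrictions to $B_1$ are bounded in $V_0(B_1)$, uniformly in $\Omega$.

Note also that $\langle La,\phi\rangle$, for fixed $\phi\in C_0^\infty(B_1)$, is sequentially weakly continuous in $a\in1_{S_v}+V_0(B_1)$, and likewise for $S_u$. Indeed, along a weakly convergent sequence, $J(Da)$ is bounded in $L^{p/(p-1)}(B_1\times\R^n,\mu)$, and a subsequence converges a.e.

\begin{lem}\label{lem:perf}
Let $\Omega_0,O'\subset B_1$ be disjoint symmetric open sets with $0\in O'$, and let $G=\Omega_0\cup O'$. Let $\bar v\in1_{S_v}+V_0(G)$ be even and locally bounded away from zero in $O'$, with $L\bar v=0$ in $\Omega_0$ and $L\bar v\le0$ in $O'$. Then there are symmetric compact neighborhoods $K_l\subset O'$ of the origin such that $v_{G\setminus K_l}\to\bar v$ a.e.
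\end{lem}

\begin{proof}
The distribution $\nu=-L\bar v$ is a non-negative Radon measure in $G$, concentrated in $O'$. Consider the open cubes $Q$ of side $h$, centered at points of $h\mathbb Z^n$, with $\overline Q\subset O'$. Avoiding countably many values of $h$, we may assume that their faces are $\nu$-null.

Given a symmetric family of radii $\rho=(\rho_Q)$ in $[0,h/4]$, let $K_\rho$ be the union of the closed balls concentric with the cubes and of radii $\rho_Q$, omitting those of radius zero. Put $v_\rho=v_{G\setminus K_\rho}$. By Lemma \ref{lem:kato}, $\nu_\rho=-Lv_\rho$ is a non-negative measure in $G$, supported in $K_\rho$.

The map $\rho\mapsto v_\rho$ is weakly continuous. Indeed, let $v'$ be a weak limit of $v_{\rho'}$ as $\rho'\to\rho$. It vanishes a.e.\ on the finitely many balls of $K_\rho$, so $v'\in1_{S_v}+V_0(G\setminus K_\rho)$. It solves the equation in $G\setminus K_\rho$ away from the centers of the cubes, and these have zero capacity since $ps<n$. Thus $v'=v_\rho$. Consequently, $\nu_\rho(Q)$ is continuous in $\rho$.

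By Brouwer's theorem, the map
\[
\rho_Q\mapsto\min\big\{h/4,\ (\rho_Q+\nu(Q)-\nu_\rho(Q))_+\big\}
\]
has a fixed point among the symmetric families. Let $v_h,\nu_h$ be the corresponding function and measure, and call $Q$ saturated if $\rho_Q=h/4$. Since $\nu_h(Q)=0$ when $\rho_Q=0$, we have
\[
\nu_h(Q)\le\nu(Q)\ \text{ for all }Q,\quad\text{with equality unless $Q$ is saturated}.
\]
Along a sequence $h\to0$, the functions $v_h$ converge weakly and a.e.\ to some $v_*\in1_{S_v}+V_0(G)$. Then $-Lv_*\le\nu$ in $G$, so $v_*\ge\bar v$ by comparison.

Let $X\subset O'$ be compact. Choose $0\le\phi\in C_0^\infty(O')$ equal to $1$ near $X$, and let $c_0>0$ be a lower bound for $\bar v$ on its support. Let $\psi_h$ be the convolution of $\phi\,(c_0-v_h)_+$ with a standard mollifier of radius $2\sqrt n\,h$. Then $\psi_h\to0$ weakly in $V_0(G)$, and $\psi_h\ge c$ on every saturated cube that meets $X$. So the union of these cubes has $\nu$-measure at most $-C\langle L\bar v,\psi_h\rangle$, which tends to zero. It follows that $-Lv_*=\nu$ in $G$, and hence $v_*=\bar v$.

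Finally, if the radius in the central cube is zero, we increase it slightly. By continuity, this changes $v_h$ arbitrarily little in $L^p$.
\end{proof}

The next proposition adds one small component on which the quotient oscillates.

\begin{prop}\label{prop:island}
Let $A=2/\gamma_0$, and let $\Omega_0\subset B_1$ be a symmetric open set, possibly empty, with $0\notin\overline{\Omega_0}$. For every small $R>0$ there is a symmetric open set $\Omega'\subset B_1$ with $0\notin\overline{\Omega'}$ such that $\Omega=\Omega_0\cup R\Omega'$ satisfies
\begin{equation}\label{eq:close}
\|u_\Omega-u_{\Omega_0}\|_{L^\infty}+\|v_\Omega-v_{\Omega_0}\|_{L^\infty}\le C(\Omega_0)R^{\frac{ps}{p-1}}
\end{equation}
and, for some $x\ne y$ in $R\Omega'$,
\begin{equation}\label{eq:jump}
\Big|\frac{u_\Omega(x)}{v_\Omega(x)}-\frac{u_\Omega(y)}{v_\Omega(y)}\Big|>\big|\log|x-y|\big|^{-A}.
\end{equation}
\end{prop}

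\begin{proof}
\emph{Step 1: the equations in $R\Omega'$.} Let $\Omega'\subset B_1$ be any symmetric open set, and write $u=u_\Omega$, $v=v_\Omega$. In this step constants may depend on $\Omega_0$. The error terms refer to $R\to0$ and are uniform in $\Omega'$ and $x$. By \eqref{eq:cut}, for $x\in R\Omega'$,
\[
L(u1_{B_R})(x)=2\int_{\Omega_0\cup S_u}\big[J(u(y)-u(x))+u^{p-1}(x)\big]k\d y .
\]
The right-hand side is bounded. So $u\le CR^{ps/(p-1)}$ in $B_R$, and \eqref{eq:close} follows by comparison in $\Omega_0$. By \eqref{eq:J},
\[
|J(u(y)-u(x))-u^{p-1}(y)|\le Cu^{p-1}(x)\min\{1,u(x)/u(y)\}^{2-p}.
\]
Since $u\ge u_{\Omega_0}>0$ in $\Omega_0\cup S_u$, the integral of this over $\Omega_0\cup S_u$ is $o(R^{ps})$. Since $u$ is even, replacing $k(x,y)$ by $k(0,y)$ costs $O(R^2)=o(R^{ps})$. Therefore
\[
L(u1_{B_R})=\Phi_u+b_uu^{p-1}+o(R^{ps}),\quad\text{in }R\Omega',
\]
where
\[
\Phi_u=2\int_{\Omega_0\cup S_u}\frac{u^{p-1}(y)}{|y|^{n+ps}}\d y,\qquad b_u=2\int_{\Omega_0\cup S_u}\frac{\mathrm dy}{|y|^{n+ps}}.
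\]
The same holds for $v$. Here $b_u-b_v$ is a fixed positive number, and
\[
\Phi_*:=2\int_{S_v}|y|^{-n-ps}\d y\le\Phi_v\le\Phi_u\le C .
\]

Fix $\Theta_0=\max\{\Theta_1,2C_*\}/\Phi_*$, and put $\Theta=\Theta_0\Phi_v\in[\Theta_1,C]$ and $\epsilon=(b_u-b_v)R^{ps}/\Theta$. Define $U,V\in V_0(\Omega')$ by
\[
U(x)=\Big(\frac{\Theta}{\Phi_uR^{ps}}\Big)^{\frac1{p-1}}u(Rx),\qquad V(x)=\Big(\frac{\Theta_0}{R^{ps}}\Big)^{\frac1{p-1}}v(Rx),\qquad x\in B_1 .
\]
These functions are bounded by $C$, and in $\Omega'$,
\[
LU=\Theta+R^{ps}\big(b_uU^{p-1}+o(1)\big),\qquad LV=\Theta+R^{ps}\big(b_vV^{p-1}+o(1)\big).
\]
By comparison, $U=(1+O(R^{ps}))V$. Hence, for small $R$ and all $|\xi|\le2$,
\begin{equation}\label{eq:signal}
\big|LU-L(\lambda_\xi V)-\Theta\epsilon(V^{p-1}-\xi)\big|\le\Theta\epsilon\delta_0,\quad\text{in }\Omega'.
\end{equation}

\emph{Step 2: the choice of $\Omega'$.} Fix a small $R$. Let $\bar v$ solve $L\bar v=0$ in $\Omega_0$ with the exterior datum
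\[
1_{S_v}+(R^{ps}/\Theta_0)^{\frac1{p-1}}\,w(\cdot/R).
\]
The integrand in \eqref{eq:cut} is non-negative. Keeping only $y\in S_v$, we obtain $L\bar v\le C_*/\Theta_0-\Phi_*/2\le0$ in $RO$. Lemma \ref{lem:perf}, with $O'=RO$, provides symmetric open sets $\Omega_l'\subset O$ with $0\notin\overline{\Omega_l'}$ such that the corresponding functions $V_l$ converge a.e.\ to $w$. Along a subsequence, $U_l$ converges a.e.\ and weakly to a bounded function $U\in V_0(O)$, and $\Theta_l,\epsilon_l$ converge to numbers $\Theta\in[\Theta_1,C(\Omega_0)]$ and $\epsilon\asymp R^{ps}$.

We test \eqref{eq:signal} with $z_l\eta^2$, where $z_l=\pm(U_l-\lambda_\xi V_l)_\pm$ and $\lambda_\xi$ is formed with $\epsilon_l$. By \eqref{eq:pt}, the integrands of the double integrals are bounded from below by $-C|D\eta|^p$, which is $\mu$-integrable. So Fatou's lemma shows that $U$ satisfies \eqref{eq:entropy}.

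By Lemma \ref{lem:chain} and the a.e.\ convergence, for large $l$ the quotient $U_l/V_l$ differs by at least $c\epsilon/2$ at two points of $\Omega_l'\cap B_{r_N}$, where $N\ge\epsilon^{-\gamma_0}$. Take $\Omega'=\Omega_l'$. Since $\Phi_u\ge\Phi_v$, the same lower bound holds for $u/v$ at the corresponding points $x,y\in R\Omega'$. Finally, $|x-y|\le8^{-N}$, so the right-hand side of \eqref{eq:jump} is at most $N^{-A}\le\epsilon^2<c\epsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Starting from the empty set, we apply Proposition \ref{prop:island} repeatedly with radii $R_j\to0$. This gives increasing open sets $\Omega_j$ and points $x_j,y_j\in\Omega_j\cap B_{R_j}$. By \eqref{eq:close}, we can take $R_j$ so small that the solutions change by at most $2^{-j}$ and the finitely many strict inequalities \eqref{eq:jump} of the earlier steps remain true. Let $\Omega=\bigcup_j\Omega_j$. The solutions converge uniformly, and their restrictions to $B_1$ converge weakly in $V_0(\Omega)$. So the limits are $u_\Omega$ and $v_\Omega$. They satisfy \eqref{eq:jump}, with $\ge$ in place of $>$, at every pair $x_j,y_j$.
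\end{proof}

\begin{thebibliography}{99}

\bibitem{A} A.~Ataei, \emph{Boundary behavior of solutions to fractional $p$-Laplacian equation}, Adv. Calc. Var. \textbf{18} (2025), 255--273; arXiv:2304.03624.

\bibitem{AT} A.~Ataei and A.~Tavakoli, \emph{A comparison method for the fractional Laplacian and applications}, arXiv:2302.06262.

\bibitem{B} K.~Bogdan, \emph{The boundary Harnack principle for the fractional Laplacian}, Studia Math. \textbf{123} (1997), 43--80.

\bibitem{BKK} K.~Bogdan, T.~Kulczycki and M.~Kwa\'snicki, \emph{Estimates and structure of $\alpha$-harmonic functions}, Probab. Theory Related Fields \textbf{140} (2008), 345--381.

\bibitem{CM} D.~Cioranescu and F.~Murat, \emph{A strange term coming from nowhere}, in: Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 45--93.

\bibitem{Co} M.~Cozzi, \emph{Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes}, J. Funct. Anal. \textbf{272} (2017), 4762--4837.

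\bibitem{DM} G.~Dal Maso and A.~Malusa, \emph{Approximation of relaxed Dirichlet problems by boundary value problems in perforated domains}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{125} (1995), 99--114.

\bibitem{DKP1} A.~Di Castro, T.~Kuusi and G.~Palatucci, \emph{Nonlocal Harnack inequalities}, J. Funct. Anal. \textbf{267} (2014), 1807--1836.

\bibitem{DKP} A.~Di Castro, T.~Kuusi and G.~Palatucci, \emph{Local behavior of fractional $p$-minimizers}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 1279--1299.

\bibitem{F} M.~Focardi, \emph{Aperiodic fractional obstacle problems}, Adv. Math. \textbf{225} (2010), 3502--3544.

\bibitem{FS} R.~L.~Frank and R.~Seiringer, \emph{Non-linear ground state representations and sharp Hardy inequalities}, J. Funct. Anal. \textbf{255} (2008), 3407--3430.

\bibitem{IM} A.~Iannizzotto and S.~Mosconi, \emph{Fine boundary regularity for the singular fractional $p$-Laplacian}, J. Differential Equations \textbf{412} (2024), 322--379.

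\bibitem{IM2} A.~Iannizzotto and S.~Mosconi, \emph{On boundary regularity for the fractional $p$-Laplacian with unbounded reactions}, arXiv:2607.28436.

\bibitem{IMS} A.~Iannizzotto, S.~Mosconi and M.~Squassina, \emph{Global H\"older regularity for the fractional $p$-Laplacian}, Rev. Mat. Iberoam. \textbf{32} (2016), 1353--1392.

\bibitem{IMS1} A.~Iannizzotto, S.~Mosconi and M.~Squassina, \emph{Fine boundary regularity for the degenerate fractional $p$-Laplacian}, J. Funct. Anal. \textbf{279} (2020), 108659.

\bibitem{JK} T.~Juszczyszyn and M.~Kwa\'snicki, \emph{Martin kernels for Markov processes with jumps}, arXiv:1509.05677.

\bibitem{KLL} M.~Kim, K.-A.~Lee and S.-C.~Lee, \emph{The Wiener criterion for nonlocal Dirichlet problems}, Comm. Math. Phys. \textbf{400} (2023), 1961--2003.

\bibitem{N} K.~Nystr\"om, \emph{Boundary Harnack inequalities for the fractional $p$-Laplacian in Reifenberg flat domains}, arXiv:2610.21689.

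\bibitem{RS} X.~Ros-Oton and J.~Serra, \emph{The boundary Harnack principle for nonlocal elliptic operators in non-divergence form}, Potential Anal. \textbf{51} (2019), 315--331.

\end{thebibliography}

\end{document}
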